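\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{condition}[proposition]{Condition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title[Integrality of open Gromov-Witten invariants]{Integrality of open Gromov-Witten invariants on Calabi-Yau three-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gopakumar-Vafa formula for open curves, starting from the formal properties of the Ekholm-Shende curve count. Up to any given area, the all-genus partition function of a Maslov zero Lagrangian of any topology is a finite product of closed Gopakumar-Vafa factors and of disk contributions placed along a link.

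When each component of the Lagrangian $L$ is a rational homology sphere, it follows that the rational numbers $F_{g,h}$ are given by a multiple cover formula with coefficients in $\Z[1/|H_1(L,\Z)|]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed symplectic Calabi-Yau three-fold and let $L$ be a spin Lagrangian of Maslov index zero. Suppose that $L$ bounds and that its components are rational homology spheres. In \cite{I} Iacovino proposed rational invariants $F_{g,h}(A)$, counting curves of genus $g$ with $h$ boundary components in a class $A\in H_2(M,L)$, with corrections by linking numbers. Disk invariants were also constructed by Fukaya \cite{Fu}, and genus zero invariants now exist in great generality \cite{HH}.

Ekholm and Shende \cite{ES1,ES2} treat all genera with no condition on $H_1(L)$. They record the boundary of each curve in the HOMFLYPT skein module of $L$ and obtain an invariant partition function $Z$. For rational homology spheres, perturbative Chern-Simons theory of rank $N$ turns $Z$ into numbers:
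$$\log\langle Z\rangle_N=\sum F_{g,h}(A)\,\hbar^{2g-2+h}N^hQ^A .$$
This is our definition of $F_{g,h}$. We do not compare it with the construction of \cite{I}.

All these invariants are defined by multivalued perturbations. Thus nothing controls their denominators, and the sum over the genus is only formal. Ooguri and Vafa \cite{OV} predicted that they are governed by integers. For closed curves the corresponding statement was proved by Ionel and Parker \cite{IP}, and its finiteness part by Doan, Ionel and Walpuski \cite{DIW}. The results we know for open curves concern special geometries: toric branes \cite{Y}, conormals of links \cite{LP,LPZ}, and explicit expansions of $Z$ in disks and annuli \cite{ES3,ELN,GL}.

In this paper we treat general pairs $(M,L)$. Theorem \ref{main} says that, up to any given area, $Z$ is the contribution of finitely many closed curves and finitely many disks, each counted with multiplicity $\pm1$ and with its standard multiple cover formula. No other bordered surface is needed. In particular the genus expansion in each class sums to a rational function of $e^{\hbar/2}$. For rational homology spheres, Theorem \ref{numbers} gives
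$$\sum F_{g,h}(A)\hbar^{2g-2+h}N^hQ^A=\sum_{A,g,h}\sum_{d\ge1}\frac{n_{g,h}(A)}{d}\Big(2\sinh\frac{d\hbar}2\Big)^{2g-2}\big(e^{dN\hbar/2}-1\big)^hQ^{dA}$$
with $n_{g,h}(A)\in\Z[1/|H_1(L,\Z)|]$. For integral homology spheres the $n_{g,h}(A)$ are therefore integers.

The virtual count enters only through the five properties in Condition \ref{axioms}, and both theorems are proved for any count that has them. Three of them (locality, deformation invariance and the product rule) refer to open and closed parts of the moduli space, whereas \cite{ES2} states its results for the whole moduli space. We explain how they arise from that construction, but we take them as our foundation and do not reprove it.

We use the clusters of \cite{IP} and, as in \cite{DIW}, compactness for currents. The closed proof rests on the computation of a model curve in each genus. We avoid the corresponding computation for bordered surfaces. Instead we show that the first obstruction to the formula depends only on the topological type of an embedded curve. The codimension one boundary of the moduli space relates different topological types, and this reduces every type to the disk.

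The paper is organized as follows. In section two we study multi-disks in the skein module. In section three we discuss holomorphic cycles and their count. In section four we define the obstruction and prove its invariance. In section five we show that it vanishes. In section six we specialize to rational homology spheres; for this we extend the integrality theorem of Liu and Peng from $S^3$ to these manifolds.

\section{Multi-disks}

Let $Y$ be an oriented three-manifold. Consider the $\Q[a^{\pm1},z]$-module generated by framed oriented links in $Y$, with the relations
$$K_+-K_-=zK_0,\qquad z\,\bigcirc=a-a^{-1},\qquad \text{positive curl}=a .$$
We complete it $z$-adically, invert $z$, and call the result $\Sk(Y)$. Put
$$v=e^{\hbar/2},\qquad \{d\}=v^d-v^{-d},\qquad z=\{1\}.$$
For each $N\geq1$ the HOMFLYPT polynomial at $a=v^N$ is defined on $\Sk(S^3)$. It shows that $\Q((z))[a^{\pm1}]$ embeds in $\Sk(S^3)$ and, for $N=1$, that no link in a handlebody is zero. We write $\sqcup$ for the union of skein elements lying in disjoint open sets.

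Let $K$ be a framed knot. The Schur functions and the power sums define skein elements $W_\lambda$ and $P_d$ in a neighborhood of $K$. A positive twist multiplies $W_\lambda$ by $\prod_{\square\in\lambda}av^{2c(\square)}$, where $c$ is the content \cite{AM}. The skein dilogarithm (see \cite[Section 2]{ELPS}, where this series is denoted $\Psi^{-1}$) is
\begin{equation}\label{dilog}
\Psi_K(x)=\exp\sum_{d\ge1}\frac{x^dP_d}{d\{d\}}=\sum_\lambda x^{|\lambda|}W_\lambda\prod_{\square\in\lambda}\frac{v^{c(\square)}}{\{\mathrm{hook}(\square)\}} .
\end{equation}
Its inverse is given by the last sum with $x$ and $c$ replaced by $-x$ and $-c$. So, if $K^-$ is $K$ with the framing lowered by one,
\begin{equation}\label{anti}
\Psi_K(x)^{-1}=\Psi_{K^-}(-ax).
\end{equation}
Let $\psi_d$ raise $v$, $a$ and all formal variables to the power $d$. Put
$$\Exp F=\exp\sum_{d\geq1}\frac{\psi_dF}{d},\qquad \Phi_g(x)=\Exp(z^{2g-2}x).$$

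Now \emph{assume that $Y$ is spin}. A framed knot defines a loop in the frame bundle. Put $\sigma(K)=-1$ if this loop lifts to a loop of the spin structure, and $\sigma(K)=1$ otherwise. A knot in $S^3$ with framing $f$ has $\sigma=(-1)^f$.

\begin{definition}
A disk of class $A$ is a pair $(K,x)$, where $K$ is a framed knot and $x=a^mQ^A$ with $m\in\Z$. A multi-disk is a finite set of disks $(K_i,x_i)$ with disjoint knots. Its value is $\bigsqcup_i\Psi_{K_i}(\sigma(K_i)x_i)$.

A closed factor of class $A$ is a series $\Phi_g(a^mQ^A)^{\pm1}$ with $g\geq0$. A standard product is the value of a multi-disk times finitely many closed factors.
\end{definition}

The classes $A$ always have positive area, and all identities are taken modulo terms of area larger than a fixed $E$.

\subsection{Crossings}
We use the pentagon relation proved by Hu \cite{Hu}. Let $K_1,K_2$ be simple curves meeting once on a punctured torus, and let $K_{12}$ be their oriented smoothing. Give them the surface framing, and number them so that the crossing in $K_1K_2$ is negative. In the skein algebra of the surface,
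\begin{equation}\label{pentagon}
\Psi_{K_1}(x_1)\Psi_{K_2}(x_2)=\Psi_{K_2}(x_2)\Psi_{K_{12}}(-x_1x_2)\Psi_{K_1}(x_1).
\end{equation}
The next lemma is the skein version of the linking and unlinking moves of \cite{EKL}.

\begin{lemma}\label{crossing}
A crossing between two different disks, of classes $A_1$ and $A_2$, can be changed without changing the value of a multi-disk, provided one adds a disk of class $A_1+A_2$ along a knot homologous to $K_1+K_2$.
\end{lemma}
\begin{proof}
At the moment of the crossing, $K_1\cup K_2$ is the spine of an embedded punctured torus. Twisting its bands we can realize any framings of $K_1$ and $K_2$. We have $\sigma(K_{12})=-\sigma(K_1)\sigma(K_2)$. Indeed all three signs are $-1$ for the translation invariant spin structure, and a change of spin structure multiplies $\sigma$ by a character of $H_1$. So (\ref{pentagon}) proves the lemma for a negative crossing. For a positive one, write the disks as inverse dilogarithms by (\ref{anti}) and use the inverse of (\ref{pentagon}).
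\end{proof}

\begin{lemma}\label{inverse}
Let $Y$ be a thickened surface, so that $\Sk(Y)$ is an algebra.
\begin{itemize}
\item[(a)] The value of a multi-disk $D\cup D'$ is the product of the values of $D$ and of a multi-disk $D''$. Here $D''$ consists of an isotopic copy of $D'$ and of disks whose classes are sums of at least two classes of $D\cup D'$.
\item[(b)] The inverse of the value of $D$ is the value of a multi-disk whose classes are sums of classes of $D$.
\end{itemize}
In both cases the homology classes of the new knots are the corresponding sums.
\end{lemma}
\begin{proof}
Keep $D$ fixed and push everything else above it by a generic ambient isotopy. At each crossing with $D$ apply Lemma \ref{crossing}, and let the new disk move with the others. Each moving disk creates finitely many disks, whose areas exceed its own by a definite amount. So the process is finite modulo area larger than $E$. This proves (a).

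For (b), add to each disk $(K,x)$ of $D$ a parallel disk $(K^-,ax)$. The value becomes $1$ by (\ref{anti}). Now apply (a).
\end{proof}

\subsection{Multi-disks in the three-sphere}

\begin{lemma}\label{lmov}
The value of a multi-disk $\{(K_i,x_i)\}$ in $S^3$ is $\Exp(z^{-2}f)$, with $f\in(a^2-1)\Z[z^2,a^{\pm1}][[x]]$. In particular it is a product of closed factors.
\end{lemma}
\begin{proof}
The theorem of Liu and Peng \cite{LP} states that, for a link with zero framings,
$$\bigsqcup_i\sum_\lambda s_\lambda(X_i)W_\lambda(K_i)=\Exp(z^{-2}f),$$
where $f$ is a series in the products $\prod_is_{\mu_i}[zX_i]$ with coefficients in $\Z[z^2,a^{\pm1}]$. Here $p_d[zX]=\{d\}p_d(X)$. Setting $p_d(X_i)=\pm x_i^d/\{d\}$, we get $f\in\Z[z^2,a^{\pm1}][[x]]$ for a union of zero framed factors $\Psi_{K_i}(x_i)^{\pm1}$.

Other framings are covered by \cite{LPZ}, or by the following argument. Let $K_j$ be $K$ with framing $j$, and let $D_j$ be the value of $(K_j,a^{-j}x)$ in a neighborhood of $K$. By (\ref{anti}) and Lemma \ref{inverse}, $D_jD_{j-1}$ is the value of a multi-disk whose disks have degree at least two in $x$. Hence $D_j$ is $D_0^{\pm1}$ times the value of such a multi-disk. Replacing the disks in order of increasing degree, we reduce to zero framings.

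Finally, the HOMFLYPT polynomial of a nonempty link vanishes at $a=\pm1$. By M\"obius inversion so does $f$.
\end{proof}

\section{Holomorphic cycles}

A \emph{target} is a symplectic six-manifold $X$, possibly not compact, with a properly embedded oriented spin Lagrangian $L$ of Maslov index zero and with brane data as in \cite[Section 2]{ES1}. These data are a vector field $\xi$ on $L$, a locally finite four-chain $B$ with $\partial B=2L$ that leaves $L$ in the directions $\pm J\xi$, and a two-chain in $L$ bounding the remaining intersection of $B$ with $L$. The field $\xi$ frames the boundary of a curve $C$. The intersections with the two chains define an integer $\lk(C)$.

We fix an antisymplectic involution $\tau$ of a neighborhood of $L$ with fixed set $L$. We only use compatible almost complex structures with $\tau^*J=-J$ near $L$.

\begin{definition}
A cycle is a compactly supported integer rectifiable two-current with positively oriented $J$-complex tangent planes and with boundary supported in $L$.

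A curve is a $J$-holomorphic map from a compact connected surface, with boundary (possibly empty) on $L$, which outside a finite set is injective on the interior and maps the interior to $X\setminus L$. Curves are taken up to reparametrization.
\end{definition}

Near $L$ a cycle $T$ has a double $\hat T=T-\tau_*T$. It is again positive, and it has no boundary because $\tau_*\partial T=\partial T$ \cite[4.1.15]{Fe}.

\begin{lemma}\label{cycles}
Every cycle is a finite sum of curves with positive multiplicities.

Let $J_n\to J$, and let $T_n$ be $J_n$-cycles of bounded area in a compact set. A subsequence converges to a $J$-cycle $T$. The areas converge, and the supports converge in the Hausdorff metric. The convergence is smooth near each point where $T$ (or $\hat T$, for a point of $L$) is a submanifold of multiplicity one.
\end{lemma}
\begin{proof}
A positive $J$-complex integral current without boundary is locally a finite sum of holomorphic disks, which are embedded and disjoint away from isolated points \cite{RT,DSS}. Apply this to $T$ away from $L$, and to $\hat T$ near $L$. The involution $\tau$ lifts to an antiholomorphic involution of the normalization of $\hat T$. The preimage of $L$ consists of its fixed circles and of finitely many points. Cut along these circles. By the constancy theorem, $T$ has constant multiplicity on each of the resulting components. This proves the first statement.

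The currents $T_n|_{X\setminus L}$ and $\hat T_n$ are calibrated by $\omega$. The Federer-Fleming theorem gives limits, with convergence of the area measures. By the local description above the limit of $\hat T_n$ has no area on $L$, so no area of $T_n$ is lost there. The monotonicity formula gives convergence of the supports. Allard's theorem and elliptic regularity give the last statement.
\end{proof}

\subsection{Transversality}
An immersed curve is \emph{nondegenerate} if its normal Cauchy-Riemann operator, which has index zero, is invertible. We call $J$ \emph{countable} if it has countably many curves. We call $J$ \emph{regular} if its curves are embedded, nondegenerate and pairwise disjoint, and meet $L$ only along their boundaries. A nondegenerate curve is isolated among curves of its topological type, so a regular $J$ is countable.

\begin{lemma}\label{generic}
Regular structures are dense. Every path can be perturbed to a path of countable structures, without moving the endpoints if these are countable. The perturbations can be supported away from $L$.
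\end{lemma}
\begin{proof}
By Stokes' theorem every curve leaves a Weinstein neighborhood of $L$. Given finitely many distinct curves, each one therefore has injective points outside this neighborhood that are not on the others. By the usual argument \cite[Chapter 3]{MS}, the universal moduli spaces of such tuples are manifolds, and the evaluations of points and of complex linear first derivatives are submersions. Double points, intersections, and interior points on $L$ have codimension at least one. Critical points have codimension at least two. The Sard-Smale theorem gives the first statement, and shows that all curves in a generic path are immersed.

By varying the first jet of $J$ along a curve near such an injective point, we can add to the normal operator any antilinear term $\alpha$ of order zero supported there. If $\kappa\ne0$ is in the kernel, unique continuation shows that $\alpha\mapsto\alpha\kappa$ is onto the cokernel. So the locus of corank $r$ is locally contained in a submanifold of codimension $r$. These conditions are independent for two distinct curves. Hence a generic path has at most one degenerate curve at each time.
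\end{proof}

\subsection{The count}
Let $\cU$ be a compact open set of cycles. Following \cite{ES1,ES2}, with the orientations of \cite{Pa}, perturb the equation near the possibly disconnected stable maps whose cycle is in $\cU$. Count the solutions $u$ that have no constant components, with weight $z^{-\chi}a^{\lk(u)}Q^{[u]}\,\partial u$. The result $Z(\cU)$ is a polynomial in the $Q^A$ with coefficients in $\Sk(L)$. From now on we \emph{assume the following properties}.

\begin{condition}\label{axioms}
\
\begin{itemize}
\item[(Z1)] $Z(\cU)$ is additive in $\cU$. It can be computed in any open set containing the cycles of $\cU$. It is preserved by isomorphisms of targets, by rescaling $\omega$, and by deforming $\omega$ in its relative class with $J$ fixed.
\item[(Z2)] Let $J$ and the brane data vary with $t\in[0,1]$. If $\bigcup_t\{t\}\times\cU_t$ is compact and open among the cycles of the family, then $Z(\cU_0)=Z(\cU_1)$.
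\item[(Z3)] In a disjoint union of targets, $Z(\cU_1\times\cU_2)=Z(\cU_1)\sqcup Z(\cU_2)$.
\item[(Z4)] The zero cycle counts $1$. An embedded nondegenerate curve $C$ transverse to the brane data counts $\epsilon(C)z^{-\chi(C)}a^{\lk(C)}Q^{[C]}\partial C$, with $\epsilon(C)=\pm1$. Changing the spin structure by $\alpha\in H^1(L,\Z_2)$ multiplies $Q^A$ by $(-1)^{\alpha(\partial A)}$.
\item[(Z5)] The count for the toric brane in $\C^3$ is $\Psi_K(\eta a^mQ)$, for some framing $K$ of its core, some $m\in\Z$ and some $\eta=\pm1$. For the resolved conifold, the coefficient of $z^{-2}$ in $\log Z$ is $\pm\sum_dQ^d/d^3$.
\end{itemize}
\end{condition}

Properties (Z1) and (Z2) are the local form of \cite[Theorem 1.1]{ES2} and of the invariance theorem of \cite{ES1}. The stable maps with cycle in $\cU$ and bounded Euler characteristic form a compact open part of the moduli space. This part is preserved by normalization and by deleting constant components, which are the operations along which the perturbations of \cite{ES2} are built. Property (Z3) corresponds to the product perturbation. In (Z4) no perturbation is needed; for the sign see \cite{So}. The first part of (Z5) is proved in \cite{ES3}. The second is the Aspinwall-Morrison formula \cite{V} combined with \cite[Theorem 1.4]{ES2}.

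When $J$ is countable, we tacitly perturb the brane data to make them transverse to the embedded curves. By (Z2) this changes no count.

\subsection{Tubes and clusters}
Let $\Sigma$ be a compact connected oriented surface of area one, extended by an outer collar. Take a rank two Hermitian bundle on it, trivialized near the boundary, with relative Chern number $-\chi(\Sigma)$. The \emph{tube} $U_\Sigma$ is a small disk bundle with the coupling symplectic form. Near each boundary circle it is an open subset of $\C/\Z\times\C^2$, with coordinates $z_j=x_j+iy_j$. There we let $\tau$ be complex conjugation, $L$ the real locus, $\xi=\partial_{x_3}$, and $B$ the two halves of $\{y_1=y_2=0\}$. We have $H_2(U_\Sigma,L)=\Z$, and the area of a cycle is its degree. If $\Sigma$ has boundary, $U_\Sigma$ contains no closed curve.

\begin{lemma}\label{tube}
Let $C$ be an embedded curve of type $\Sigma$, transverse to the brane data, with interior disjoint from $L$. After rescaling $\omega$, a neighborhood of $C$ is isomorphic to a tube. The counts in the two correspond under $Q=a^{\lk(C)}Q^{[C]}$.
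\end{lemma}
\begin{proof}
Choose an area preserving diffeomorphism $\Sigma\to C$, and extend it equivariantly to the collar. The framings identify the normal bundles along the boundary. This identification extends because the Maslov index vanishes. The proof of the symplectic neighborhood theorem now applies, equivariantly near the boundary.

In a thin neighborhood, the part of $B$ adjacent to $L$ is isotopic to the standard one. The remaining pieces of the two chains are cycles crossing $C$ or $\partial C$ transversely. They contribute $d\lk(C)$ to a map of degree $d$.
\end{proof}

Let $J$ be regular, and give the set of curves of area at most $E$ the Hausdorff metric. A \emph{cluster} is a compact open subset $\cO$ of this set. We denote by $\partial\cO$ the union of the boundaries of its curves. It is a compact countable union of circles, so it disconnects no open set.

A limit of curves has connected support, so it is a multiple of a single curve. Moreover, each component of a cycle close to $\sum m_iC_i$ lies in a tube around one $C_i$ and is Hausdorff close to it. By Lemma \ref{cycles}, the cycles of area at most $E$ with all components in $\cO$ therefore form a compact open set. Let $Z(\cO)$ be their count. By (Z1) and (Z3), disjoint clusters satisfy
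\begin{equation}\label{product}
Z(\cO\cup\cO')=Z(\cO)\sqcup Z(\cO').
\end{equation}

A precompact open set $V$ is \emph{isolating} if no curve of area at most $E$ contained in $\overline V$ meets $\partial V$. This condition is open in $J$. When $H_2(X,L)=\Z$, the cycles in $V$ of area at most $E$ have a count $Z(V)$, which is locally constant in $J$. For regular $J$ the curves in $V$ form a cluster. If $J$ is countable, every curve $C$ has arbitrarily small isolating neighborhoods. Indeed we can take $\{\mathrm{dist}(\cdot,C)<r\}$, where $r$ is not the maximum of this distance on any curve.

\section{Invariance}

A standard product is \emph{subordinate} to a cluster $\cO$ if two conditions hold. For each of its disks, $(A,[K])$ is a sum of pairs $([C],[\partial C])$ with $C\in\cO$ bordered. The class of each closed factor is a sum of classes of closed curves of $\cO$. We will prove the following statement by induction.

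\medskip
\noindent$(S_k)$ \emph{Let $J$ be regular, on any target, and let $\cO$ be a cluster whose curves have area larger than $E/(k+1)$. Let $Y$ be a connected spin three-manifold with a spin embedding of a neighborhood of $\partial\cO$ in $L$. Then in $\Sk(Y)$ the count $Z(\cO)$ is a standard product subordinate to $\cO$.}
\medskip

For $k=0$ the cluster is empty and there is nothing to prove. In this section we fix $k\ge1$ and \emph{assume $(S_{k-1})$}.

\subsection{The defect}
Suppose that $\Sigma$ has $h$ boundary circles. Join the $h$ solid tori of the Lagrangian of $U_\Sigma$ by one-handles, to form a spin handlebody $H$ of genus $h$. For $h=0$ let $H$ be a ball. We work in $\Sk(H)[Q]/Q^{k+1}$.

For $h>0$, let $\cG(H)$ be the set of values of multi-disks in which each disk of degree $d$ is homologous to $d\,\partial\Sigma$. It is a group by Lemma \ref{inverse}. For $h=0$, let $\cG(H)$ be the group generated by the closed factors. It contains all standard products, by Lemma \ref{lmov}. Put
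$$I(H)=\{\delta\in\Sk(H): 1+Q^k\delta\in\cG(H)\}.$$
This is an additive group. For the ball it is $z^{-2}\Z[z^2,a^{\pm1}]$.

\begin{definition}
Suppose that $F=G+Q^k\delta$ with $G\in\cG(H)$. The defect of $F$ is the class of $\delta$ in $\Sk(H)/I(H)$.
\end{definition}

The defect does not depend on $G$, because $\cG(H)$ is a group. A spin embedding $H\to H'$ that preserves the class of the boundary maps $\cG(H)$ to $\cG(H')$, unless $h=0<h'$, a case that will not occur. It therefore preserves defects.

Let $J$ be countable, and let $C$ be a nondegenerate curve as in Lemma \ref{tube}. By Lemma \ref{cycles}, $C$ is the only cycle of degree one in a small isolating neighborhood $V$. Perturbing $J$ and applying $(S_{k-1})$ in degree at most $k-1$, we see that $Z(V)$ has a defect $\delta(V)$.

\begin{lemma}\label{sum}
Let $\cO$ and $Y$ be as in $(S_k)$. Only finitely many curves $C_1,\dots,C_r$ of $\cO$ have area at most $E/k$. Let $V_i$ be sufficiently small isolating neighborhoods of them. Extend the inclusion of a neighborhood of $\partial C_i$ to any embedding $\iota_i:H_i\to Y$. Then
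\begin{equation}\label{sumformula}
Z(\cO)=G+\sum_iQ_i^k\,\iota_i(\delta_i),\qquad Q_i=a^{\lk(C_i)}Q^{[C_i]},
\end{equation}
where $G$ is a standard product subordinate to $\cO$ and $\delta_i$ represents $\delta(V_i)$. If all $\delta(V_i)$ vanish, the conclusion of $(S_k)$ holds for $\cO$.
\end{lemma}
\begin{proof}
A limit $mC$ of curves of area at most $E/k$ has $m<(k+1)/k$, so $m=1$. Since $C$ is isolated among cycles, there are finitely many such curves.

Take the $V_i$ disjoint, and so small that their clusters $\cO_i$ lie in $\cO$. Let $\cO_0$ be the rest of $\cO$. We replace the factors of $Z(\cO)=\bigsqcup_iZ(\cO_i)$ one at a time, ending with $\cO_0$.

For $i\geq1$, choose a connected neighborhood $Y_i$ of $\partial\cO_i$ in $\iota_i(H_i)$. We require that its closure avoid the sets $\partial\cO_j$ not yet treated and the links already constructed. This is possible since these sets do not disconnect. By $(S_{k-1})$, applied in the tube in degree at most $k-1$,
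$$Z(\cO_i)=G_i+Q_i^k\delta_i\quad\text{in }\Sk(Y_i),$$
with $G_i$ subordinate to $\cO_i$. The curves of $\cO_0$ have area larger than $E/k$. So $Z(\cO_0)$ is a subordinate standard product in the complement of all these links, again by $(S_{k-1})$. The product of $Q_i^k$ with any nonconstant term has area larger than $E$. This gives (\ref{sumformula}).

If $\delta(V_i)=0$, then $1+Q_i^k\delta_i\in\cG(H_i)$. Shrink the $\iota_i(H_i)$ to thin neighborhoods of spines, disjoint from each other and from the link of $G$. The union of $G$ with these products is $Z(\cO)$.
\end{proof}

In particular $\delta(V)$ does not depend on $V$. Indeed, perturb $J$ to a regular structure and apply (\ref{sumformula}) with $Y=H$. Two choices of $V$ then have the defect of the same smaller neighborhood. We denote this common value by $\delta(J,C)$.

\subsection{Independence of the almost complex structure}
The following argument adapts the cluster isotopy of \cite{IP}.

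\begin{proposition}\label{type}
There is an element $\delta_\Sigma\in\Sk(H)/I(H)$, depending only on $\Sigma$ and on the spin structure of $H$, such that $\delta(J,C)=\epsilon(C)\delta_\Sigma$ for every $C$ of type $\Sigma$.
\end{proposition}
\begin{proof}
By Lemma \ref{tube} we can work in $U_\Sigma$, with curves close to the zero section.

Consider first a path $(J_t,C_t)$ of nondegenerate curves with countable endpoints. By Lemma \ref{generic} we can assume that every $J_t$ is countable. A small isolating neighborhood of $C_t$ remains isolating for nearby $t'$, and $C_{t'}$ is its only cycle of degree one. By (Z2), $\epsilon$ and $\delta$ are constant along the path. So they extend to locally constant functions on all nondegenerate pairs.

Any two structures for which the zero section is holomorphic are joined by a path $J_t$ of such structures: interpolate the metrics linearly and take the polar decomposition. As in the proof of Lemma \ref{generic}, we can assume that the normal operator is invertible except at finitely many times, where it has corank one. It remains to see that $\epsilon\delta$ does not change at such a time $t_0$.

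Let $\kappa$ span the kernel. Choose a variation $\dot J$, supported near an interior point where $\kappa\ne0$, whose effect on the equation of the zero section is nonzero in the cokernel. Choose a function $\rho$ vanishing on the zero section, with $d\rho(\kappa)=1$ near this point. Extend $J_t$ to a family $J_{t,s}$, $s\in\R^3$, by the variations $\dot J,\rho\dot J,\rho^2\dot J$.

By Lyapunov-Schmidt reduction, the nearby curves are the zeros of a real function $f(t,s,x)$, where $x\kappa$ is the component in the kernel. The nondegenerate curves are those with $f_x\neq0$. At $(t,s)=(t_0,0)$, the derivative of $f$ in the direction $\rho^j\dot J$ is $cx^j+O(x^{j+1})$ with $c\ne0$. Hence $(f,f_x,f_{xx})$ is a submersion at $(t_0,0,0)$. Locally $\{f=0\}$ is thus a manifold, divided into two connected sides by the hypersurface $\{f_x=0\}$. Let $(\epsilon_\pm,\delta_\pm)$ be the values on the two sides.

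The hypersurface contains folds, that is, points with $f_{xx}\neq0$. Take a short path of structures crossing a fold transversely, and perturb it to a path of countable structures. The fold persists. At the time of the fold choose a small isolating neighborhood $V$ of the degenerate curve. Just before that time, say, $V$ contains exactly two cycles of degree one, with values $(\epsilon_\pm,\delta_\pm)$. Just after it, $V$ contains none. Since $Z(V)$ does not change, (Z4) gives $\epsilon_++\epsilon_-=0$ and (\ref{sumformula}) gives $\delta_++\delta_-=0$.
\end{proof}

\section{Higher genus}

We continue to assume $(S_{k-1})$, and we compare the defects of different surfaces.

\subsection{Boundary nodes}

\begin{proposition}\label{nodes}
\
\begin{itemize}
\item[(a)] Let $\Sigma'$ be obtained from a bordered surface $\Sigma$ by attaching an oriented band. If $\delta_\Sigma=0$ for all spin structures, the same holds for $\delta_{\Sigma'}$.
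\item[(b)] Let $\Sigma'$ be obtained from a closed surface $\Sigma$ by removing a disk. Let $\iota$ embed its solid torus in the ball as a zero framed unknot. Then
$$(a^k-a^{-k})\,\delta_\Sigma=\pm\,\iota(\delta_{\Sigma'}).$$
\end{itemize}
\end{proposition}
\begin{proof}
We first construct a target $X$ containing an immersed curve $C$ of type $\Sigma$.

In case (a), plumb a thin tube $U_\Sigma$ to itself at the two feet of the band, by the map $(z_1,z_2,z_3)\mapsto(-z_2,z_1,z_3)$. This map preserves all the data. The new Lagrangian is a neighborhood of the union of an arc and of the oriented smoothing $K_0$ of $\partial C$. Embed it in the handlebody $Y$ of $\Sigma'$, so that $K_0$ goes to the framed link $\partial\Sigma'$. Give it the spin structure induced by an arbitrary one on $Y$.

In case (b), choose flat coordinates at a point of the zero section of $U_\Sigma$, in which $C=\{z_2=iz_1,\ z_3=0\}$. Make the tube thin, and take $L=\R^3\cap U_\Sigma$, with $\tau,\xi,B$ given by the same formulas as before. Let $Y$ be a ball containing $L$, and let $K_0$ be the zero framed unknot.

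In both cases $H_2(X,L)=\Z$, and in case (a) there are no closed curves. The double of $C$ has an ordinary node at the origin. Choose $J$ standard near the origin, such that $C$ is holomorphic and nondegenerate. Then $C$ has a continuation $C_J$ for nearby $J$. The projections of the two branches of its double to the $(z_1,z_2)$-plane meet at one real point. Let $\gamma(J)$ be the difference of their $z_3$-coordinates there, divided by $i$ in case (b). This is a real function, and it is a submersion since the evaluation maps are. Applying Lemma \ref{generic} to a path on which $\gamma$ changes sign, we find a countable $J_0$ with $\gamma(J_0)=0$.

Let $V$ be a small isolating neighborhood of $C_{J_0}$. Choose regular $J_\pm$ close to $J_0$ with $\pm\gamma(J_\pm)>0$. They have the same count $Z(V)$.

We claim that every cycle $T\neq C_{J_\pm}$ of degree one in $V$ is a curve of type $\Sigma'$, with $\lk=0$ and with framed boundary isotopic to $K_0$. By Lemma \ref{cycles}, $T$ is close to $C_{J_0}$, and it is a graph over it away from the node. Near the node, $\hat T$ is a complex analytic curve. Its projection to the $(z_1,z_2)$-plane is a divisor whose real equation is close to that of a node. By the Morse lemma, in suitable real coordinates this divisor is
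$$w_1w_2=c\quad\text{in case (a)},\qquad w_1^2+w_2^2=c\quad\text{in case (b)}.$$
It is reduced, so the projection is birational. If $c=0$, then $\hat T$ has two smooth branches. So $T$ is an immersed curve close to $C_{J_0}$, and it equals $C_{J_\pm}$. If $c\neq0$, then $\hat T$ is a graph over an annulus, and $T$ is one of the halves into which the real locus divides it. This attaches a band in case (a), and makes a hole in case (b). The boundary projects injectively to the real plane, so it is $K_0$ with the framing $\partial_{x_3}$. No interior point projects to a real point, so the interior misses $B$. This proves the claim.

Let $n_\pm$ be the sum of the signs of these curves. In case (a) the curves $C_{J_\pm}$ have $\lk=0$, and their boundaries differ by a crossing. In case (b) they are closed, one with $\lk=1$ and the other with $\lk=-1$. Their signs are equal. Indeed, embed $Y$ in $S^3$, put $a=v$, and compare the terms of lowest order in $z$ of the two counts of degree one. By the skein relations, the equality of these counts now reads $(n_+-n_-\pm1)z^{1-\chi(\Sigma)}K_0=0$. Hence $n_+-n_-=\pm1$.

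Finally, compute the defect of $Z(V)$ in $Y$ for $J_+$ and for $J_-$, using (\ref{sumformula}) and Proposition \ref{type}. In case (a), the curves $C_{J_\pm}$ contribute zero. For the other curves we can take $\iota_i$ isotopic to the identity. So $(n_+-n_-)\delta_{\Sigma'}=0$. In case (b) we get $(n_+-n_-)\iota(\delta_{\Sigma'})=\pm(a^k-a^{-k})\delta_\Sigma$.
\end{proof}

\begin{lemma}\label{step}
If the defect of the disk vanishes for both spin structures, then $(S_k)$ holds.
\end{lemma}
\begin{proof}
Every connected bordered surface is obtained from the disk by attaching bands. So its defect vanishes by Proposition \ref{nodes}(a).

Let $\Sigma$ be closed. The counts in $U_\Sigma$ do not involve $a$, and a product of closed factors determines its exponents. Hence $\delta_\Sigma$ has a representative $\delta\in\Q((z))$. By Proposition \ref{nodes}(b), $(a^k-a^{-k})\delta\in z^{-2}\Z[z^2,a^{\pm1}]$. Therefore $\delta\in z^{-2}\Z[z^2]$, that is, $\delta_\Sigma=0$. Now apply Lemma \ref{sum}.
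\end{proof}

\subsection{The disk}
The toric brane is
$$L=\{|z_1|^2-1=|z_2|^2=|z_3|^2,\ z_1z_2z_3\in\R_{\geq0}\}\subset\C^3 .$$
On a curve, the function $z_1z_2z_3$ is real along the boundary, hence constant. If the constant were not zero, then $z_2/z_3$ would be constant, and then so would each coordinate, being nonvanishing with constant modulus on the boundary. So the only curve is the unit disk in the $z_1$-axis. Its normal boundary condition is $\zeta_3=\overline{z_1\zeta_2}$, which has no nonzero holomorphic solution. Thus the disk is nondegenerate.

Schwarz reflection gives an antiholomorphic involution $\tau$. Near $L$ there is a K\"ahler potential that vanishes on $L$ together with its differential. Its average under $\tau$ differs from it to third order. Interpolating between the two, we deform $\omega$ so that $\tau$ becomes antisymplectic near the boundary of the disk. By (Z1) and (Z5), $\delta_{D^2}$ is then, up to a sign and a power of $a$, the defect of $\Psi_K(\eta a^mQ)$.

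\begin{lemma}\label{sign}
For both spin structures, $\eta=\sigma(K)$.
\end{lemma}
\begin{proof}
By (Z4), $\eta\sigma(K)$ does not depend on the spin structure. Suppose that it is $-1$, and put $y=\sigma(K)a^mQ$. The count is
$$\Psi_K(-y)=\Psi_K(y)^{-1}\big(1+y^2P_2/\{2\}+O(Q^3)\big).$$
By (\ref{anti}), the defect of the disk vanishes for $k=1$. So $(S_1)$ holds by Lemma \ref{step}, and we may take $k=2$. Then $\delta_{D^2}$ is $\pm P_2/\{2\}$ times a power of $a$. On an unknot with framing $f$, the element $P_2=W_{(2)}-W_{(1,1)}$ has the value
$$a^{2f}\Big(\frac{v^{2f}+v^{-2f}}2\cdot\frac{a^2-a^{-2}}{\{2\}}+\frac{\{2f\}}2\cdot\frac{(a-a^{-1})^2}{z^2}\Big).$$
So the coefficient of $z^{-2}$ in $P_2/\{2\}$ is $a^{2f}\big(\frac14(a^2-a^{-2})+\frac f2(a-a^{-1})^2\big)$, which is not integral. On the other hand, by (Z5), $\delta_{S^2}$ has a representative with no term in $z^{-2}$. This contradicts Proposition \ref{nodes}(b).
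\end{proof}

\subsection{The product formula}
Let $(M,L)$ be a closed target, and let $Y$ be the connected sum of the components of $L$. Removing a ball does not change the skein module, so the total count $Z$ can be read in $\Sk(Y)$.

\begin{theorem}\label{main}
Assume Condition \ref{axioms}. For every $E$ there is a framed link $\bigcup_iK_i\subset Y$ such that, modulo terms of area larger than $E$,
$$Z=\prod_j\Phi_{g_j}\big(a^{m'_j}Q^{A'_j}\big)^{\pm1}\cdot\bigsqcup_i\Psi_{K_i}\big(\sigma(K_i)a^{m_i}Q^{A_i}\big).$$
Both products are finite, the classes $A'_j$ come from $H_2(M)$, and $[K_i]=\partial A_i$.

In particular, the coefficient of each $Q^A$ in $Z$ is a finite combination of links with coefficients in $\Z[a^{\pm1},v^{\pm1},\{1\}^{-1},\{2\}^{-1},\dots]$.
\end{theorem}
\begin{proof}
By Lemma \ref{sign} the defect of the disk vanishes for every $k$. So all $(S_k)$ follow by induction from Lemma \ref{step}. For a regular $J$ on $M$, the set of all curves of area at most $E$ is a cluster, and its areas are bounded away from zero. Apply $(S_k)$ with $k$ large.

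The last statement follows from (\ref{dilog}), since the $W_\lambda$ and the coefficients of $\Phi_g^{\pm1}$ are defined over this ring.
\end{proof}

\section{Integrality of the Gromov-Witten invariants}

In this section we \emph{assume that the components of $L$ are rational homology spheres}. Then so is $Y$. Put $R=\Z[1/|H_1(Y,\Z)|]$.

Take the LMO invariant of links in $Y$ \cite{LMO,BGRT}, evaluate it on the defining representation of $\mathfrak{gl}_N$, and divide by its value on the empty link. This gives a map
$$\langle\,\cdot\,\rangle_N:\Sk(Y)\to\Q((\hbar)),\qquad a\mapsto v^N .$$
For $N=1$ it sends a link to $v$ raised to the sum of the entries of its linking matrix.

\subsection{Surgery}
We can obtain $Y$ from a Heegaard splitting of $S^3$ by regluing with powers $e_1,\dots,e_r$ of Dehn twists. Their curves, placed on parallel copies of the surface, form a framed link $c=\bigcup_jc_j$. If $\ell$ is its linking matrix and $e=\mathrm{diag}(e_j)$, then $|\det(1+\ell e)|=|H_1(Y,\Z)|$.

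If this order is odd, we take all $e_j$ even. This is possible for the following reason. The two handlebody groups surject onto the stabilizers of their Lagrangians in $Sp(2g,\Z_2)$. The two Lagrangians remain transverse after regluing, so we can assume that the gluing map acts trivially on homology mod $2$. For $g\ge3$ it is then a product of squares of Dehn twists \cite{Hum}. The spin structure of $S^3$ extends over these surgeries, so $Y$ and $S^3$ induce the same spin structure on the complement of $c$.

Let $K$ be a link disjoint from $c$. Through the Poincar\'e-Birkhoff-Witt isomorphism, the Kontsevich integral of $K\cup c$ is a formal differential operator $\mathsf D_K(\partial)$ on $\mathfrak{gl}_N^{\,r}$ with constant coefficients. If $c$ is colored by representations $V_j$, the invariant is $\mathsf D_K\phi|_0$, where $\phi(u)=\prod_j\tr_{V_j}e^{u_j}$. In particular $P_d$ corresponds to $\tr e^{du}$, and parallel copies correspond to products of functions.

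The Kontsevich integral is the exponential of a sum of connected diagrams \cite{BGRT}. A connected diagram of degree $m\ge2$ has at most $m+1\le 3m/2$ legs. Therefore
\begin{equation}\label{operator}
\mathsf D_K=\exp\Big(\frac\hbar2\sum\ell_{ij}\,\partial_i\cdot\partial_j\Big)\sum_{m\geq0}\hbar^m\mathsf D_{K,m},\qquad \mathrm{ord}\,\mathsf D_{K,m}\le 3m/2 .
\end{equation}
We use the surgery formula in the form
\begin{equation}\label{surgery}
\langle K\rangle_N=\frac{\mathsf D_K\phi|_0}{\mathsf D_\emptyset\phi|_0},\qquad \phi=\exp\Big(-\sum_j\frac{e_j\tr u_j^2}{2\hbar}\Big),
\end{equation}
where the two Gaussians are paired by Wick's rule.

To derive (\ref{surgery}) we may assume $e_j=\pm1$, by taking parallel copies. Let $\Omega$ be the Duflo function, and define $\mathsf D_K^!$ by $\mathsf D_K\phi|_0=\mathsf D^!_K(\Omega\phi)|_0$. By \cite{BL}, up to a factor independent of $K$, the LMO invariant is the formal Gaussian integral of $\mathsf D_K^!(w)$ against $\Omega(\hbar w)\exp(\frac\hbar2\sum e_j\tr w_j^2)$. Since $\Omega$ is an even eigenfunction of the Laplacian, the Laplace transform of this weight is a constant times $\Omega\phi$. This is (\ref{surgery}).

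\subsection{Multi-disks in rational homology spheres}

\begin{proposition}\label{qhs}
Let $D$ be the value of a multi-disk $\{(K_i,x_i)\}$ in $Y$. There is a series $f\in(a^2-1)R[[z^2,a-1,x]]$ such that $\langle D\rangle_N=\Exp(z^{-2}f)|_{a=v^N}$ for all $N$.
\end{proposition}
\begin{proof}
We imitate the surgery by disks in $S^3$, and then specialize their variable to a root of unity. Let $\bar c_j$ be a parallel of $c_j$ with the opposite orientation, and put $\theta_j(y)=\Psi_{c_j}(y)\Psi_{\bar c_j}(y)$. Write $1/(2\sinh(s/2))=\sum_ib_is^{2i-1}$, so that $b_0=1$. Up to a term independent of $u_j$,
\begin{equation}\label{theta}
\log\theta_j(y)=2\sum_{i\geq0,\ m\geq1}b_i\,\hbar^{2i-1}\Li_{2-2i-2m}(y)\,\frac{\tr u_j^{2m}}{(2m)!}.
\end{equation}
The polylogarithms occurring here belong to $\Q[1/(1-y)]$. Moreover $\Li_{-2s}(y)+\Li_{-2s}(1/y)$ is $-1$ for $s=0$ and vanishes for $s>0$.

Fix a prime $p$ that does not divide $|H_1(Y,\Z)|$. Let $t$ be a new variable, and define
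\begin{align*}
\phi_t&=\prod_j\theta_j(t)^{e_j},&\zeta&=-1,&&\text{if $p$ is odd},\\
\phi_t&=\prod_j\big(\theta_j(\sigma(c_j)t)\,\theta_j(\sigma(c_j)t^2)\big)^{e_j/2},&\zeta&=e^{2\pi i/3},&&\text{if $p=2$}.
\end{align*}
We discard the factor independent of $u$. By (\ref{theta}), $\phi_\zeta$ and $\phi_{\zeta^p}$ are then both equal to the Gaussian $\phi$ of (\ref{surgery}). Put
$$W(t)=\frac{z^2}{a^2-1}\log\frac{\mathsf D_D\phi_t|_0}{\mathsf D_\emptyset\phi_t|_0}.$$

As power series in $t$, the numerator and the denominator are values of multi-disks in $S^3$. For $p=2$ this holds exactly. For $p$ odd it holds after changing the signs of some variables, an operation that commutes with $\psi_p$. By Lemma \ref{lmov}, $W$ is the specialization at $a=v^N$ of a series in $\Q[[z^2,a-1,x,t]]$ independent of $N$. Define
$$\psi'_d=\frac{z^2(a^{2d}-1)}{d\,\{d\}^2(a^2-1)}\,\psi_d .$$
These operators satisfy $\psi'_d\psi'_{d'}=\psi'_{dd'}$. For $p\nmid d$ they preserve the series with coefficients in $\Z_{(p)}$, because $\{d\}^2/z^2\in d^2+z^2\Z[z^2]$. Since $(1-\psi'_p)\sum_d\psi'_d=\sum_{p\nmid d}\psi'_d$, Lemma \ref{lmov} gives
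\begin{equation}\label{dwork}
(1-\psi_p')W\in\Z_{(p)}[[z^2,a-1,x,t]].
\end{equation}

Next we show that the coefficients of $W$ are rational functions of $t$. Give $\hbar,u,\partial$ the weights $1,\frac12,-\frac12$. In (\ref{operator}) and (\ref{theta}), the only nonconstant terms without positive weight are the two leading quadratic forms. There are finitely many other terms of each weight. Write the leading form of $\log\phi_t$ as $-\sum e_j(t)\tr u_j^2/2\hbar$, so that $e_j(0)=0$ and $e_j(\zeta)=e_j(\zeta^p)=e_j$. Let $\Pi$ be the product of the factors $1-y$ over the arguments $y$ of the $\theta_j$, and put
$$\Delta(t)=\Pi^{r+1}\det(1+\ell e(t))\in\Z[t].$$
By Wick's rule, for each $N$ every coefficient of $W$ in $\hbar$ and $x$ lies in $\Q[t,1/\Delta]$. The coefficient of a power of $\hbar$ is a polynomial in $N$. By interpolation, every coefficient of $W$ in $z^2,a-1,x$ lies in $\Q[t,1/\Delta]$.

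Now $\Delta(0)=1$, and $\Delta(\zeta)$ and $\Delta(\zeta^p)$ are units of $\Z_{(p)}[\zeta]$. By (\ref{surgery}), the series $W_Y=W(\zeta)=W(\zeta^p)$ specializes to $z^2(a^2-1)^{-1}\log\langle D\rangle_N$ for all $N$. In particular it has rational coefficients and does not depend on $p$.

Each coefficient of (\ref{dwork}) has the form $q(t)/(\Delta(t)\Delta(t^p))^s$, with $q$ a polynomial. Its Taylor coefficients are $p$-integral, so $q\in\Z_{(p)}[t]$. Setting $t=\zeta$, we find that $(1-\psi_p')W_Y$ is $p$-integral. The same is then true of
$$f/(a^2-1):=\prod_{p'\text{ prime}}(1-\psi'_{p'})\,W_Y .$$
This holds for every $p$ not dividing $|H_1(Y,\Z)|$. By M\"obius inversion, $f$ is the required series.
\end{proof}

\begin{theorem}\label{numbers}
Assume Condition \ref{axioms}. There are unique $F_{g,h}(A)\in\Q$ and $n_{g,h}(A)\in\Z[1/|H_1(L,\Z)|]$, for $g,h\geq0$, such that for all $N$
\begin{align*}
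\log\langle Z\rangle_N&=\sum_{A,g,h}F_{g,h}(A)\,\hbar^{2g-2+h}N^hQ^A\\
&=\sum_{A,g,h}\sum_{d\geq1}\frac{n_{g,h}(A)}d\,\{d\}^{2g-2}(v^{dN}-1)^hQ^{dA}.
\end{align*}
They do not depend on the almost complex structure or on the perturbation. Moreover:
\begin{itemize}
\item[(a)] If the mod $2$ cycle $B$ is null-homologous, then $n(A)=n_{0,1}(A)/2$ belongs to $\Z[1/|H_1(L,\Z)|]$, and
$$F_{0,1}(A)=\sum_{dA'=A}\frac{n(A')}{d^2}.$$
\item[(b)] If the components of $L$ are three-spheres, then for each $A$ the series $\sum_{g,h}n_{g,h}(A)z^{2g}(a-1)^h$ belongs to $\Z[z^2,a^{\pm1}]$.
\end{itemize}
\end{theorem}
\begin{proof}
By Theorem \ref{main} and Proposition \ref{qhs}, up to any area
$$\langle Z\rangle_N=\Exp\Big(z^{-2}\sum_Af_AQ^A\Big)\Big|_{a=v^N},\qquad f_A\in R[[z^2,a-1]].$$
The $f_A$ are determined by the series $\langle Z\rangle_N$, by induction on the area. So they are invariants, and they do not depend on $E$. The $n_{g,h}(A)$ are their coefficients. Expanding in $\hbar^2$ and $N\hbar$ gives the $F_{g,h}(A)$. For (b), use Lemma \ref{lmov} in place of Proposition \ref{qhs}.

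For (a), observe that the closed curves and the bordered curves form two disjoint clusters. Apply $(S_k)$ to each. The bordered curves give a multi-disk, whose contribution to $f_A$ is divisible by $a^2-1$. The closed curves have even $\lk$, so their contribution is a Laurent polynomial in $a^2$. In both cases the coefficient of $a-1$ is divisible by $2$. The formula for $F_{0,1}$ is the coefficient of $\hbar^{-1}N$.
\end{proof}

\begin{remark*}
If $L$ bounds, as in \cite{I}, then $B$ can be chosen as in \textup{(a)}. The two-chain in the brane data may then exist only over $R$. In that case the exponents of $a$ in Theorem \ref{main} lie in $R$. The proofs do not change, since Lemma \ref{tube} absorbs $\lk(C)$ into $Q$, and $a^m\in R[[a-1]]$ for $m\in R$.
\end{remark*}

\end{document}
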